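\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbf R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\gap}{\par\vskip2mm\noindent}

\begin{document}
\title{LINEAR ISOTOPY OF PL HOMEOMORPHISMS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1958 Thom introduced the space $L_n$ of PL (=piecewise linear) homeomorphisms of an $n$-simplex which fix the boundary. A path in this space, called a linear isotopy, is obtained by choosing a triangulation and moving the images of its vertices. We show that $L_n$ has the homotopy groups of $\Diff(D^n,\partial)$ for $n\le4$. For $n\ge5$ we show that its path components correspond bijectively to the polyhedral $(n-5)$-chains in the simplex with coefficients in the smooth mapping class group of $S^4$ (Theorem 2).

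This group is nontrivial by a recent theorem of Kang, Park and Taniguchi. Hence Thom's question on the vanishing of the homotopy groups of $L_n$ is answered in every dimension: they all vanish for $n\le3$, and $L_n$ is not even path connected for $n\ge4$ (Theorem 1).
\end{abstract}
\footnotetext{2020 {\it Mathematics Subject Classification}, 57Q37, 57R10, 57R50.\\
{\it Key words and phrases}. Simplexwise linear homeomorphisms; linear isotopy; smoothing; diffeomorphisms of the 4-sphere.}

\section{Introduction}
Let $\Delta$ be an $n$-simplex in $\R^n$, $n\ge1$. For a finite rectilinear triangulation $K$ of $\Delta$, let $L(K)$ be the set of homeomorphisms $f$ of $\Delta$ such that\\
(i) {\it $f$ is the identity on $\partial\Delta$}, and\\
(ii) {\it $f$ is affine on each simplex of $K$}.\\
Such a map is determined by the images of the interior vertices, so $L(K)$ is an open subset of a Euclidean space. It grows when $K$ is subdivided. Let $L_n=L(\Delta)$ be the union of all the $L(K)$ with the direct limit topology. Every path in $L_n$ lies in a single $L(K)$ and is called a {\it linear isotopy}.

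The Alexander trick joins each element of $L_n$ to the identity by a PL isotopy, but the triangulation of the domain moves during that isotopy. The basic problem on $L_n$ is whether the triangulation can be held fixed, if we may choose it as fine as we like. We prove the following.
\gap{\bf Theorem 1}. {\it For $n\le3$ the space $L_n$ is weakly contractible. For every $n\ge4$ some element of $L_n$ is not linearly isotopic to the identity with respect to any triangulation. For $n\ge5$ there are continuum many linear isotopy classes.}
\gap
Thom introduced these spaces in his study of the smoothing of triangulated manifolds, and he asked whether their homotopy groups vanish ((5.2) in \cite{T}; see also \cite{Ho} and \cite{CHHS}). For $n=2$, after the work of Cairns \cite{Ca}, Ho \cite{Ho} and Bing and Starbird \cite{BS}, Bloch, Connelly and Henderson \cite{BCH} proved that each $L(K)$ is a cell. Starbird \cite{St2} proved that $L_3$ is path connected, which he called the Alexander linear isotopy theorem. On the other hand, Kuiper \cite{Ku} showed that the groups $\pi_i(L_n)$ cannot vanish for all $i$ and $n$. To our knowledge, the first dimension in which they fail to vanish was unknown, and $\pi_0(L_n)$ was unknown for every $n\ge4$.

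We deduce Theorem 1 from a classification. Set
$$G=\pi_0\Diff^+(S^4)=\pi_0\Diff(D^4,\partial),$$
which is an abelian group. A {\it polyhedral $d$-chain} in $\Delta$ is a collection of functions $z_V:V\to G$, indexed by the affine $d$-planes $V$ of $\R^n$, all but finitely many of which are zero. Each $z_V$ is required to vanish outside $\Delta$ and to be constant on the open $d$-simplices of some triangulation of $V\cap\Delta$. We identify functions which agree almost everywhere on $V$. Let $\Ch_d(\Delta)$ be the group of these chains.

Let $n\ge5$ and $f\in L_n$. At almost every point of an $(n-5)$-plane $V$, the map $f$ induces a homeomorphism between the normal 4-spheres. We will show that this homeomorphism determines an element of $G$, and that these elements form a chain $z(f)$.
\gap{\bf Theorem 2}. {\it {\rm(i)} If $n\le4$, then $\pi_i(L_n)\cong\pi_i\Diff(D^n,\partial)$ for all $i\ge0$.\\
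{\rm(ii)} If $n\ge5$, then $z$ induces a bijection $\pi_0(L_n)\to\Ch_{n-5}(\Delta)$.}
\gap
For example, a linear isotopy class in dimension 5 is a finite set of points of $\Delta$ labelled by nonzero elements of $G$. In all higher dimensions too the obstruction is local and lies in codimension five, and exotic spheres contribute nothing to it.

The proof of Theorem 2 uses only classical results. For the negative statements in Theorem 1 and in the corollary below we also need $G\ne0$. This was announced by Gabai, Gay and Hartman \cite{GGH} and is proved in the preprint \cite{KPT} of Kang, Park and Taniguchi. The next theorem, combined with Watanabe's result $\pi_1\Diff(D^4,\partial)\ne0$ \cite{Wa}, shows independently of \cite{KPT} that $L_n$ is weakly contractible only for $n\le3$.
\gap{\bf Theorem 3}. {\it For $n\ge4$ and $i\ge1$, the group $\pi_i(L_n,\id)$ contains a copy of $\pi_i\Diff(D^4,\partial)$.}
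\gap
Starbird \cite{St1} also proved a linear isotopy theorem for embeddings of complexes in $\R^3$. We determine the dimensions in which it holds.
\gap{\bf Corollary}. {\it The following statement is true for $n\le4$ and false for $n\ge5$. Given a compact polyhedron $X\subset\R^n$ and an orientation-preserving PL homeomorphism $h$ of $\R^n$, the inclusion of $X$ and $h|_X$ are joined by a path of embeddings which are affine on the simplices of one triangulation of $X$.}
\gap
Our method is to compare PL maps with those which are nonsingular in the sense of Clarke \cite{Cl}. The latter can be exchanged for diffeomorphisms, by convolution in one direction (compare \cite{KT}) and by Whitehead's secant approximation \cite{Wh} in the other. We then remove the singular points one simplex at a time. This plan, and the idea of an obstruction chain, come from Munkres's smoothing theory \cite{M1}; see also \cite{CDV} for the smoothing of a single map in dimensions 3 and 4. The relation with diffeomorphism groups in dimensions 2 and 3 is already present in \cite{BCH} and \cite{He}.

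The difference from \cite{M1} is that each of our modifications must be reached by a linear isotopy. For this the diffeomorphism of a normal sphere must be isotopic to the identity, whereas in \cite{M1} it only has to extend over the disc. The two conditions differ only for $S^4$, and this accounts for the form of Theorem 2.

\section{Definitions and facts quoted from the literature}
A PL map of $\R^m$ will be affine on the cells of a finite decomposition of $\R^m$ into convex polyhedra; the only exception is the map $h$ of the corollary. Elements of $L(\Delta)$ are extended to $\R^n$ by the identity. Homotopy groups are based at the identity.
\gap{\it Definition}. A {\it cone} is a convex polyhedral cone with apex $0$, and $\sigma^\circ$ denotes the relative interior of a cone $\sigma$. A {\it fan} is a finite complex of simplicial cones whose union is $\R^m$. A {\it subfan} $\cS$ is a subcomplex of a fan, and $|\cS|$ is its union. A map $f$ is {\it homogeneous} if $f(tx)=tf(x)$ for $t\ge0$, and {\it conical} if it is linear on each cone of some fan.
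\gap{\it Definition}. A {\it linear family} is a family of PL maps $f_p$, depending continuously on a point $p$ of a compact space, which are affine on the cells of one decomposition. If $g$ is a fixed PL map and $A_p$ is a continuous family of linear maps, then $A_p\circ f_p\circ g$ is again a linear family. Note that $g\circ f_p$ need not be one.
\gap{\it Definition}. Let $B\subset\R^m$ be a cone with nonempty interior, possibly $\R^m$ itself. Let $C(B)$ be the set of orientation-preserving conical homeomorphisms of $\R^m$ which are the identity outside $B$. We always use fans in which $B$ is a union of cones, and we give $C(B)$ the direct limit topology over these fans.

The continuous maps from a compact space to $C(B)$ or $L(\Delta)$ are exactly the linear families. Indeed, a linearly independent set of maps meets each term of the direct limit in a finite set and so is closed and discrete. Hence a compact set spans a vector space of finite dimension.
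\gap{\it Definition}. The {\it linear parts} of a PL map $f$ at $x$ are its derivatives on the $m$-cells containing $x$. Let $\partial f(x)$ be their convex hull. We call $f$ {\it regular} at $x$ if $\partial f(x)\subset\GL^+_m$. Let $\Reg(B)\subset C(B)$ consist of the maps which are regular at all $x\ne0$, and $\Reg_0(B)\subset\Reg(B)$ of those which are also regular at $0$. The {\it tangent map} of $f$ at $x$ is the conical map
$$df_x(w)=\lim_{t\to+0}(f(x+tw)-f(x))/t.$$
We write $\|Df-Dg\|$ for the essential supremum of the norm of the difference of the derivatives.
\gap{\bf Fact 2.1}. {\it Let $f$ be a PL map of $\R^m$ which agrees with a conical map outside a compact set and all of whose linear parts have positive determinant. Then $f$ is proper, and it is a homeomorphism if its degree is one.}

Indeed, $f$ is injective on each cell, so it is proper with finite fibres. Its local degree at $x$ is the number of preimages near $x$ of a generic point near $f(x)$, and hence is positive. The local degrees along each fibre add up to the degree.
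\gap{\it Definition}. Let $H(B)$ be the group of orientation-preserving homogeneous homeomorphisms of $\R^m$ which are the identity outside $B$ and restrict to diffeomorphisms of $\R^m-\{0\}$, with the $C^\infty$ topology. Let $\Diff(D^n,\partial)$ be the group of diffeomorphisms of $\R^n$ supported in the unit disc.
\gap{\bf Fact 2.2} (\cite{Wh}; Section 9 in \cite{M2}). {\it Let $F_p$ be a compact family of maps from a finite simplicial complex to $\R^m$, smooth on each simplex and continuous in $p$ in the $C^1$ topology. Given $\eta>0$, there is one subdivision on whose simplices the affine interpolants of all the $F_p$ are $\eta$-close to $F_p$ in the $C^1$ norm.}

We apply this to a polyhedral sphere about $0$ and extend homogeneously. Thus a compact family $g_p$ in $H(B)$ is approximated by a linear family of conical maps $f_p$, equal to the identity outside $B$, with $\|Df_p-Dg_p\|<\eta$. If $g_p=\id$, then $f_p=\id$.
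\gap{\bf Fact 2.3}. {\it The multiplication map $\SO(n+1)\times\Diff(D^n,\partial)\to\Diff^+(S^n)$ is a homotopy equivalence. For $n\le3$ the group $\Diff(D^n,\partial)$ is contractible} (Smale \cite{Sm1} for $n=2$, Hatcher \cite{Ha} for $n=3$).

By rescaling along rays, $H(B)$ deformation retracts onto the group of orientation-preserving diffeomorphisms of $S^{m-1}$ supported in $B$. If $B\ne\R^m$, then in a suitable stereographic chart $B\cap S^{m-1}$ is a compact star-shaped neighborhood of the origin. Conjugating by dilations, we obtain
$$H(\R^m)\simeq\Diff^+(S^{m-1}),\qquad H(B)\simeq\Diff(D^{m-1},\partial)\quad(B\ne\R^m).$$
In particular $\pi_0H(B)\to\pi_0H(\R^m)$ is always bijective.
\gap{\bf Fact 2.4} (Cerf \cite{Ce}). {\it For $n\ge6$ the group of smooth pseudoisotopies of $S^{n-1}$ is connected. Consequently:\\
{\rm(1)} an orientation-preserving diffeomorphism of $S^{n-1}$ which extends to a diffeomorphism of $D^n$ is isotopic to the identity;\\
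{\rm(2)} a diffeomorphism of $S^{n-1}\times[0,1]$ which is the identity near the boundary is isotopic, through such maps, to one which preserves the second coordinate.}
\gap{\bf Fact 2.5} ($\Gamma_5=\Gamma_6=0$; \cite{KM}, \cite{Sm2}, \cite{Ce}). {\it Every compactly supported diffeomorphism of $\R^4$ is pseudoisotopic to the identity by a compactly supported pseudoisotopy. The group $\Diff(D^5,\partial)$ is connected.}
\gap{\bf Fact 2.6} (\cite{Hu}, \cite{RS}). {\it A triangulated PL ball has a subdivision which collapses simplicially to a vertex. The closure of the complement of a top-dimensional simplex in a PL sphere is a PL ball. An orientation-preserving PL embedding of an $n$-simplex in $\R^n$ extends to a compactly supported PL homeomorphism of $\R^n$.}
\gap{\bf Fact 2.7} (Theorem 1.1 in \cite{KPT}). {\it Some orientation-preserving diffeomorphism of $S^4$ is not smoothly isotopic to the identity, that is, $G\ne0$.}

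\section{Theorems 1 and 2 in terms of cones}
The spaces $C(B)$ are better suited to induction than $L_n$, because the tangent maps of their elements belong to spaces of the same kind. For $m\ge6$ define $\Ch(B)$ in the same way as $\Ch_d(\Delta)$, using the linear subspaces $V\subset\R^m$ of codimension five. Here each $z_V$ vanishes outside $B$ and is constant on the open $(m-5)$-dimensional cones of some fan in $V$.
\gap{\bf Theorem 4}. {\it Let $B\subset\R^m$ be a cone with nonempty interior.\\
{\rm(i)} If $m\le5$, then $\Reg(B)\to C(B)$ is a weak homotopy equivalence and $\pi_iC(B)\cong\pi_iH(B)$ for all $i\ge0$. These isomorphisms commute with enlargement of $B$ and, for $B=\R^m$, with the inclusions of $\GL_m^+$. In particular $\pi_0C(\R^5)=G$.\\
{\rm(ii)} If $m\ge6$, then the map $z$ defined below induces a bijection $\pi_0C(B)\to\Ch(B)$.}
\gap
To define $z$, fix an isomorphism $\R^m/V\cong\R^5$ for each subspace $V$ of codimension five. Let $f\in C(B)$. Choose a fan on which $f$ is linear and in which $V$ is a union of cones. If $x$ lies in the relative interior of a cone spanning $V$, then
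$$df_x(w+v)=df_x(w)+df_x(v)\quad\text{for } w\in\R^m,\ v\in V.\leqno(1)$$
Hence $df_x$ induces a conical homeomorphism $\R^m/V\to\R^m/df_x(V)$. Identify the target with $\R^5$ so that this map preserves orientation. We obtain an element of $C(\R^5)$, which is well defined up to composition on the left with $\GL_5^+$. Its path component is $z_V(f)(x)\in\pi_0C(\R^5)=G$. The same words define $z(f)$ for $f\in L(\Delta)$ and affine planes $V$.

For a compactly supported homeomorphism $g$ of $\R^n$, define a homogeneous homeomorphism $\hat g$ of $\R\times\R^n$ by
$$\hat g(r,y)=(r,\,rg(y/r))\ \text{ for } r>0,\qquad\hat g(r,y)=(r,y)\ \text{ for } r\le0.$$
Let $B$ be the cone over $\{1\}\times\Delta$. For $g\in L(\Delta)$ we have $\hat g\in C(B)$. The linear parts of $\hat g$ are block triangular, so $\hat g\in\Reg(B)$ if and only if $g$ is regular everywhere. On diffeomorphisms supported in $\Delta$, the map $g\mapsto\hat g$ realizes the equivalence $\Diff(D^n,\partial)\simeq H(B)$.
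\gap{\it Proof of Theorem 2 under Theorem 4}. Let $B$ be the cone over $\{1\}\times\Delta$, so that $m=n+1$. Let $K$ be a triangulation of $\Delta$. If $f\in C(B)$ is linear on the cones over the simplices of $K$, then $f(1,v)=\lambda_v(1,v')$ for each vertex $v$, where $\lambda_v>0$ and $v'\in\Delta$. Moving all the $\lambda_v$ to 1 is a deformation retraction of the space of these $f$ onto $\{\hat g:g\in L(K)\}$. Passing to the limit over $K$, we see that $g\mapsto\hat g$ is a weak homotopy equivalence $L(\Delta)\to C(B)$.

Now (i) follows from Theorem 4 (i). Taking cones identifies $\Ch_{n-5}(\Delta)$ with $\Ch(B)$. The restriction of $d\hat g_{(1,y)}$ to $\{0\}\times\R^n$ is $dg_y$, so $z(g)$ corresponds to $z(\hat g)$. Hence (ii) follows from Theorem 4 (ii).\qed
\gap{\it Proof of Theorem 1 under Theorem 4}. For $n\le3$ combine Theorem 2 (i) with Fact 2.3. For $n\ge4$ combine Theorem 2 with Fact 2.7. If $n\ge5$, then continuum many $(n-5)$-planes meet $\Int\Delta$, and each carries a nonzero chain. There are no more classes than this because $L_n$ has the cardinality of the continuum.\qed

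\section{Theorem 4 in the case $m\le5$}
The two lemmas of this section hold in every dimension.
\gap{\bf Lemma 5} (Smoothing of regular maps). {\it There are isomorphisms $\sm:\pi_i\Reg(B)\to\pi_iH(B)$, $i\ge0$, which commute with enlargement of $B$ and have the following properties.\\
{\rm(1)} Given a based family $g_p$, $p\in S^i$, in $H(B)$, there is $\eta>0$ as follows. If $f_p$ is a based linear family of conical maps, equal to the identity outside $B$, and $\|Df_p-Dg_p\|<\eta$, then $f_p\in\Reg(B)$ and $\sm[f]=[g]$.\\
{\rm(2)} Let $f,h\in\Reg(\R^m)$. Assume that $h$ is the identity outside a cone $B'$ and that $f$ agrees with a linear map on a neighborhood of $B'-\{0\}$. Then $f\circ h\in\Reg(\R^m)$ and $\sm[f\circ h]=\sm[f]\sm[h]$ in $\pi_0H(\R^m)$.}
\gap{\it Proof of Lemma 5}. Let $f_p$ be a linear family in $\Reg(B)$. For $\delta>0$ and a unit vector $x$, consider all the linear parts of $f_p$ at points $x'$ with $|x'-x|<\delta$. Let $Q_\delta(p,x)$ be the open $\delta$-neighborhood of their convex hull. Call $\delta$ {\it admissible} if all the $Q_\delta(p,x)$ lie in $\GL_m^+$.

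Every small $\delta$ is admissible. Indeed, for small $\delta$ each of the balls lies in the open star of some ray $\R_+v$ of the fan. The convex hull then lies in $\partial f_p(v)$, and the union of these sets over $p$ and $v$ is a compact subset of $\GL_m^+$.

Let $\delta$ be admissible. Consider families $g_p$ of homogeneous maps, equal to the identity outside $B$, which are either smooth off $0$ or linear families of conical maps. Call such a family {\it $\delta$-subordinate} to $f$ if the derivative of $g_p$ at $x$, or each of its linear parts at $x$, lies in $Q_\delta(p,x)$ for all $p$ and all unit vectors $x$. In each of the two classes, the subordinate families form a convex set.

If $g$ is subordinate to $f$, then by Euler's identity $(1-t)f_p(x)+tg_p(x)=Mx$ for some $M\in Q_\delta(p,x)$. This is nonzero, so $g_p$ is proper and has degree one. Therefore $g_p\in H(B)$ in the smooth case, and $g_p\in\Reg(B)$ in the conical case by Fact 2.1.

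Smooth subordinate families exist. Take a smooth probability density $\varphi$ with compact support in $\Int B$, and set
$$S_\epsilon f(x)=x+\int(f-\id)(x-\epsilon|x|y)\,\varphi(y)\,dy.$$
This map is homogeneous and smooth off $0$, and $S_\epsilon\id=\id$. It is the identity outside $B$, since $x\notin B$ and $y\in B$ imply $x-\epsilon|x|y\notin B$. Its derivative is
$$\int Df(x-\epsilon|x|y)\varphi(y)\,dy+O(\epsilon).$$
Hence $S_\epsilon f_p$ is $\delta$-subordinate to $f_p$ for small $\epsilon$.

Define $\sm[f]$ to be the class of any based smooth family subordinate to $f$. By convexity it does not depend on the family or on $\delta$. Applying $S_\epsilon$ to homotopies and to concatenations, we see that it depends only on $[f]$ and that $\sm$ is a homomorphism for $i\ge1$. It clearly commutes with enlargement of $B$.

We prove (1). Choose $\delta<1/2$ so small that the $2\delta$-neighborhood of the convex hull of $\{Dg_p(x'):|x'-x|<\delta\}$ lies in $\GL_m^+$ for all $p$ and all unit vectors $x$. Let $\eta=\delta/2$. Then $Q_\delta(p,x)$ lies in $\GL_m^+$ and contains $Dg_p(x)$. By Euler's identity again, $f_p$ has the same degree as $g_p$. Thus $f_p\in\Reg(B)$, and $g$ is subordinate to $f$.

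By (1) and Fact 2.2, $\sm$ is surjective. Assume that $\sm[f^0]=\sm[f^1]$. Let $\delta$ be admissible for both families, and let $g^j$ be a based smooth family which is $\delta/2$-subordinate to $f^j$. Approximate a based homotopy from $g^0$ to $g^1$ by Fact 2.2. By the argument for (1) we obtain a based homotopy in $\Reg(B)$, and its ends are $\delta$-subordinate to $f^0$ and $f^1$. Since $f^j$ is subordinate to itself, convexity gives $[f^0]=[f^1]$. Thus $\sm$ is injective.

For (2), let $A$ be the linear map. Then $f\circ h=f+A(h-\id)$. Near each point other than $0$ this map equals $f$ or $A\circ h$, so it is regular there. Take $B=\R^m$ and an even density $\varphi$. Then $S_\epsilon$ is a linear operator which fixes linear maps. For small $\epsilon$ we have $S_\epsilon f=A$ on the support of $S_\epsilon h$, and hence
$$S_\epsilon(f\circ h)=S_\epsilon f+A(S_\epsilon h-\id)=S_\epsilon f\circ S_\epsilon h.$$
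This proves (2).\qed
\gap
We next describe a map near a cone. Let $\sigma\ne\{0\}$ be a simplicial cone in $B$ of codimension $k\ge1$, and let $V$ be its span. Choose linear coordinates $(u,x)\in\R^{m-k}\times\R^k$ in which $\sigma=\{u_i\ge0\text{ for all }i,\ x=0\}$, and write $B+V=\R^{m-k}\times B_\sigma$. Set
$$\rho(u)=\max(0,\min_iu_i),\qquad U_\epsilon=U_\epsilon(\sigma)=\{(u,x):|x|_\infty<\epsilon\rho(u)\}.$$
The set $U_\epsilon$ is an open neighborhood of $\sigma^\circ$, and its closure is a cone contained in $U_{2\epsilon}\cup\partial\sigma$. We will repeatedly use the following property:
$$\text{\it A cone disjoint from $\sigma^\circ$ is disjoint from $U_\epsilon$ for small $\epsilon$.}\leqno(*)$$
To see this, cut the cone into cones on which $\rho$ and $|x|_\infty$ are linear. On their generators $x=0$ implies $\rho=0$, so $\rho$ is bounded by a constant multiple of $|x|_\infty$. Applying $(*)$ to the half-spaces outside those facets of $B$ which do not contain $\sigma$, we find that $U_\epsilon\cap(B+V)\subset B$ for small $\epsilon$.

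Call $f$ {\it uniform along} $\sigma$ if its tangent map is the same at all points of $\sigma^\circ$. This tangent map then satisfies (1) of Section 3. A map which is linear on a fan is uniform along all cones of the fan.

Let $f_p$ be a linear family in $C(B)$, parametrized by a disc, whose members are uniform along $\sigma$. On each cone of its fan which meets $\sigma^\circ$, the map $f_p$ agrees with its tangent map along $\sigma$. Choose a continuous family $A_p\in\GL_m^+$ with $A_p=f_p$ on $\sigma$. This is possible because the disc is contractible and $k\ge1$. If $\sigma\subset\partial B$, take $A_p=I$. By $(*)$, for small $\epsilon$ we have
$$A_p^{-1}f_p(u,x)=(u+a_p(x),\,c_p(x))\quad\text{on }U_\epsilon,\leqno(2)$$
where $a_p$ and $c_p$ are linear families of conical maps and $c_p\in C(B_\sigma)$. We call $c_p$ the {\it normal map} of $f_p$ along $\sigma$. The linear parts of (2) are block triangular. Hence $f_p$ is regular at $(u,x)\in U_\epsilon$ if and only if $c_p$ is regular at $x$.

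Let $\cS$ be a subfan with $|\cS|\subset B$. Say that $f\in C(B)$ is {\it adapted} to $\cS$ if it is regular outside $|\cS|$ and uniform along each cone of $\cS$. Then its normal map along a maximal cone $\sigma$ of $\cS$ lies in $\Reg(B_\sigma)$.
\gap{\bf Lemma 6} (Removal of a cone). {\it Let $f_p$ be a linear family in $C(B)$, parametrized by a disc and adapted to $\cS$. Let $\sigma\ne\{0\}$ be a maximal cone of $\cS$ of codimension $k\ge1$. Assume that the normal maps $c_p$ admit a homotopy $c_{p,s}$, $0\le s\le1$, in $\Reg(B_\sigma)$ with $c_{p,0}=c_p$ and $c_{p,1}\in\Reg_0(B_\sigma)$. Then there is a homotopy $f_{p,t}$ of $f_p$ in $C(B)$ such that $f_{p,1}$ is adapted to $\cS-\{\sigma\}$ and uniform along $\sigma$. It is constant for each $p$ for which $c_{p,s}$ is constant.}
\gap{\it Proof of Lemma 6}. We spread the homotopy $c_{p,s}$ over many concentric shells. Choose a fan in $\R^k$ on which all the $c_{p,s}$ are linear, and generators $v_i$ of its rays with $|v_i|_\infty=1$. Write $x=\sum x_iv_i$ in terms of the generators of a cone containing $x$, and set $w(x)=\sum x_i\ge|x|_\infty$. For a map $e$ which is linear on this fan, and $r\ge0$, set
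$$Te(r,x)=\sum_i\min\big(x_i,\max(0,2r-w(x))\big)\,e(v_i).$$
Then $Te(r,x)=e(x)$ if $w(x)\le r$, and $Te(r,x)=0$ if $w(x)\ge2r$. The Lipschitz constant of $Te$ is at most a fixed multiple of $\max|e(v_i)|$. For a positive integer $\nu$ set
$$\gamma_{p,t}(r,x)=c_p(x)+\sum_{l=1}^\nu T\big(c_{p,\,tl/\nu}-c_{p,\,t(l-1)/\nu}\big)(4^{-l}r,x).$$
This equals $c_p(x)$ if $w(x)\ge r/2$ or $x\notin B_\sigma$, and it equals $c_{p,t}(x)$ if $w(x)\le4^{-\nu}r$. The intervals $[4^{-l},2\cdot4^{-l}]$ are disjoint. Hence near any point with $r>0$, the map $\gamma_{p,t}$ is the sum of some $c_{p,s}(x)$ and at most one of the $\nu$ terms.

The sets $\partial c_{p,s}(x)$ for $x\ne0$ and the sets $\partial c_{p,1}(0)$ together form a compact subset of $\GL_k^+$. Choose $\kappa>0$ such that every matrix within distance $\kappa$ of this subset has determinant at least $\kappa$. Fix $\nu$ so large that each of the $\nu$ terms has Lipschitz constant less than $\kappa$.

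Let $\epsilon$ be so small that (2) holds, that $U_\epsilon\cap(B+V)\subset B$, and that $U_\epsilon$ meets no cone of $\cS$ other than $\sigma$. Set
$$f_{p,t}(u,x)=f_p(u,x)+A_p\big(0,\ \gamma_{p,t}(\epsilon\rho(u),x)-c_p(x)\big).$$
The added term is a sum of fixed conical functions multiplied by vectors which depend continuously on $(p,t)$. Hence $f_{p,t}$ is a linear family. The added term vanishes outside $B$, and its support lies in $U_\epsilon\cup\partial\sigma$. It vanishes identically if $t=0$ or if $c_{p,s}$ is constant in $s$.

On $U_\epsilon$ we have $A_p^{-1}f_{p,t}(u,x)=(u+a_p(x),\gamma_{p,t}(\epsilon\rho(u),x))$. Consider a point $(u,x)$ of $U_\epsilon$, and assume that $x\ne0$ or $t=1$. Every convex combination of the linear parts at this point has the form
$$\begin{pmatrix}I&M_1\\ \epsilon M_2&M_3\end{pmatrix},\qquad\det M_3\ge\kappa,$$
where the $M_j$ are bounded independently of $\epsilon$, $p$, $t$ and the point. Its determinant $\det(M_3-\epsilon M_2M_1)$ is positive if $\epsilon$ is small enough. Thus $f_{p,t}$ is regular on $U_\epsilon-\sigma$, and $f_{p,1}$ is regular on all of $U_\epsilon$. In particular all linear parts of $f_{p,t}$ have positive determinant. The degree does not depend on $t$, so $f_{p,t}\in C(B)$ by Fact 2.1. Moreover $f_{p,1}$ is regular outside $|\cS|-\sigma^\circ$.

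It remains to check uniformity. Near $\sigma^\circ$ we have $f_{p,1}(u,x)=A_p(u+a_p(x),c_{p,1}(x))$. Let $\sigma'$ be a nonzero proper face of $\sigma$, given by $u_i=0$ for $i\in J$. Near its relative interior $\rho(u)=\max(0,\min_{i\in J}u_i)$. There the added term is a conical function of $x$ and the $u_i$, $i\in J$, alone, and so it is uniform along $\sigma'$. The relative interiors of the remaining nonzero cones of $\cS$ do not meet its support.\qed
\gap{\it Proof of Theorem 4 (i)}. Let $B'\subset\R^k$ be a cone with nonempty interior. If $c\in\Reg_0(B')$ and $M\in\partial c(0)$, then the linear parts of $(1-t)c+tM$ lie in $\partial c(0)$. Take for $M$ the mean of $Dc$ over the unit ball if $B'=\R^k$, and the identity otherwise. We see that $\Reg_0(B')$ deformation retracts onto $\GL_k^+$ in the first case and onto a point in the second. By Lemma 5 and Fact 2.3 it follows that
$$\Reg_0(B')\to\Reg(B')\text{ is a weak homotopy equivalence for }k\le4.\leqno(3)$$

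Let $m\le5$, and let $f_p$, $p\in D^i$, be a linear family in $C(B)$ with $f_p\in\Reg(B)$ for $p\in\partial D^i$. It is adapted to the subfan $\cS$ formed by those cones of its fan which lie in $B$ and have dimension less than $m$. Let $\sigma\ne\{0\}$ be a maximal cone of $\cS$. Its codimension is at most four, and the normal maps $c_p$ lie in $\Reg_0(B_\sigma)$ for $p\in\partial D^i$. By (3) the family $c_p$ can be deformed in $\Reg(B_\sigma)$, relative to $\partial D^i$, into $\Reg_0(B_\sigma)$. By Lemma 6 we can deform $f_p$, relative to $\partial D^i$, to a family adapted to $\cS-\{\sigma\}$.

After finitely many such steps only the cone $\{0\}$ is left, and the family lies in $\Reg(B)$. Hence $\Reg(B)\to C(B)$ is a weak homotopy equivalence. The other assertions follow from Lemma 5.\qed

\section{Lemmas for Theorem 4 in the case $m\ge6$}
{\bf Lemma 7}. {\it Let $m\ge6$ and $f,g\in C(B)$.\\
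{\rm(1)} The collection $z(f)$ belongs to $\Ch(B)$, vanishes where $f$ is regular, and depends only on the path component of $f$.\\
{\rm(2)} If $z(f)=z(g)$, then $z(f\circ g^{-1})=0$.}
\gap{\it Proof of Lemma 7}. (1) The function $z_V(f)$ is constant on the open cones used in its definition. Where $f$ is regular, and in particular outside $B$, the normal map lies in the path connected space $\Reg_0(\R^5)$. Hence $z_V(f)$ vanishes there.

Fix a fan on which $f$ is linear, and assume that $V$ is not spanned by one of its cones. Then almost every $x\in V$ lies in the relative interior of a cone whose span properly contains $V$. After linear changes of coordinates, the element of $C(\R^5)$ defined at $x$ has the form $(u,y)\mapsto(u+a(y),c(y))$ with $c\in C(\R^k)$ and $k\le4$. We can scale $a$ to zero, and $C(\R^k)$ is path connected by Theorem 4 (i). Thus $z_V(f)=0$, and only finitely many $V$ contribute to $z(f)$.

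A path $f_t$ in $C(B)$ is linear on one fan. At almost every $x\in V$ its normal maps therefore form a path in $C(\R^5)$, and so $z(f_0)=z(f_1)$.

(2) Let $V'$ have codimension five. Choose a fan on which $f$ and $g$ are linear and in which $g^{-1}(V')$ is a union of cones. For almost every $y\in V'$, the point $g^{-1}(y)$ lies in $\sigma^\circ$ for a cone $\sigma\subset g^{-1}(V')$ of codimension five. The normal maps $c_f$ and $c_g$ along $\sigma$ are joined by a path in $C(\R^5)$. Composing this path on the right with $c_g^{-1}$, we join $c_f\circ c_g^{-1}$ to the identity. Up to linear conjugation and composition on the left with $\GL_5^+$, this map is the normal map of $f\circ g^{-1}$ at $y$. Both operations preserve the path component of the identity.\qed
\gap{\bf Lemma 8} (Approximation with one conical point). {\it Let $\Delta\subset\R^n$ be an $n$-simplex containing $0$. Let $\Phi_t$, $0\le t\le1$, be homeomorphisms of $\R^n$ which are the identity outside $\Delta$ and restrict to a continuous path of diffeomorphisms of $\R^n-\{0\}$. Assume that they agree with a path $\theta_t$ in $H(\R^n)$ on a fixed ball about $0$. For each $\eta>0$ there is a path $g_t$ in $L(\Delta)$ such that $\|Dg_t-D\Phi_t\|<\eta$ and $g_t$ is regular off $0$. If $\Phi_0=\id$, then $g_0=\id$.}
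\gap{\it Proof of Lemma 8}. Let $B'$ be the cone generated by $\Delta$, so that $\theta_t\in H(B')$. Fix a smooth function $\chi$ which equals 1 near $0$ and is supported in a ball where $\Phi_t=\theta_t$ and where $\Delta$ coincides with $B'$. Approximate $\theta_t$ by conical maps $c_t$ as in Fact 2.2, and set
$$F_t=\Phi_t+\chi\cdot(c_t-\theta_t).$$
Then $F_t$ is the identity outside $\Delta$, and $\|DF_t-D\Phi_t\|$ is as small as we wish. Since $F_t=c_t$ near $0$, the maps $F_t$ are smooth on each simplex of one triangulation of $\Delta$. Let $g_t$ be their interpolants given by Fact 2.2.

The matrices $D\Phi_t(x)$, $x\ne0$, form a compact subset of $\GL_n^+$, and all the linear parts of $g_t$ at $x\ne0$ are close to $D\Phi_t(x)$. Hence $g_t$ is regular off $0$, and $g_t\in L(\Delta)$ by Fact 2.1.\qed
\gap{\bf Lemma 9}. {\it {\rm(1)} Let $n\ge5$, and let $\Delta\subset\R^n$ be an $n$-simplex. Every element of $\pi_0H(\R^{n+1})$ has the form $\sm[\hat g]$, where $g\in L(\Delta)$ is regular everywhere and linearly isotopic to the identity in $L(\Delta)$.\\
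{\rm(2)} Let $\Delta\subset\R^5$ be a $5$-simplex with vertex $0$. Every path component of $C(\R^5)$ contains $dh_0$ for some $h\in L(\Delta)$ which is regular off $0$.}
\gap{\it Proof of Lemma 9}. (1) If $n=5$, take $g=\id$, by Fact 2.5. Let $n\ge6$, and assume that $0\in\Int\Delta$. The given class is $[\hat\Phi]$ for a diffeomorphism $\Phi$ of $\R^n$ supported in the interior of a round shell about $0$ in $\Int\Delta$. By Fact 2.4 (2) we can assume that
$$\Phi(x)=\theta_{\lambda(|x|)}(x).$$
Here $\theta_s$, $0\le s\le1$, is a smooth loop of norm-preserving elements of $H(\R^n)$ based at the identity. The function $\lambda$ is smooth with values in $[0,1]$, equals 1 near $0$, and vanishes beyond the shell.

The maps $\Phi_t(x)=\theta_{t\lambda(|x|)}(x)$ satisfy the hypotheses of Lemma 8, with $\Phi_0=\id$ and $\Phi_1=\Phi$. We obtain a linear isotopy from the identity to a map $g$ for which $\|Dg-D\Phi\|$, and hence $\|D\hat g-D\hat\Phi\|$, is arbitrarily small. By Lemma 5 (1), $\hat g\in\Reg(\R^{n+1})$ and $\sm[\hat g]=[\hat\Phi]$.

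(2) Represent a given element of $\pi_0H(\R^5)$ by $\hat\phi$, where $\phi$ is a diffeomorphism of $\R^4$ supported in the interior of the unit disc. By Fact 2.5 there is a diffeomorphism of $(0,\infty)\times\R^4$ which equals $\id\times\phi$ for $r\le1$ and is the identity for $r\ge2$ and outside $(0,\infty)\times D^4$. Conjugate it by $(r,y)\mapsto(r,ry)$ and extend it by the identity. The resulting homeomorphism of $\R^5$ is a diffeomorphism off $0$ and equals $\hat\phi$ near $0$. It is supported in a simplex $\Delta'$ with vertex $0$ which does not depend on $\phi$.

Lemma 8, applied to the constant path, gives $h\in L(\Delta')$ which is regular off $0$. By Lemma 5 (1) we have $\sm[dh_0]=[\hat\phi]$. By Theorem 4 (i) this proves the assertion for $\Delta'$. It follows for $\Delta$, because conjugation by a linear isomorphism carrying $\Delta'$ to $\Delta$ permutes the path components of $C(\R^5)$.\qed
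\gap
Call $c\in\Reg(B')$, $B'\subset\R^k$, {\it trivial} if $\sm[c]$ is the identity element of $\pi_0H(\R^k)$. By Lemma 5 and Fact 2.3, this holds if and only if $c$ is joined to the identity by a path in $\Reg(B')$. For $k\le4$ every $c$ is trivial. For $k=5$, by Theorem 4 (i), $c$ is trivial if and only if it is joined to the identity in $C(\R^5)$. For larger $k$ we have the following criterion, which plays the part of the cycle condition in \cite{M1}.
\gap{\bf Lemma 10}. {\it Let $k\ge6$, and let $b\in C(\R^{k+1})$ be regular outside one closed ray $\ell$. Then the normal map $c$ of $b$ along $\ell$ is trivial.}
\gap{\it Proof of Lemma 10}. A conical map is uniform along any ray. Hence we can assume that $\ell=\{u\ge0,\ x=0\}\subset\R\times\R^k$ and that, for some $\kappa>0$,
$$b(u,x)=(u+a(x),c(x))\quad\text{for }|x|<3\kappa u.$$
Choose a homogeneous function $d$ on $\R^{k+1}$ which is smooth and positive off $\ell$ and equals $|x|$ for $|x|\le2\kappa u$. Let $\varphi$ be an even smooth probability density on $\R^{k+1}$ with compact support, and set
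$$F(\zeta)=\int b(\zeta-\epsilon d(\zeta)y)\,\varphi(y)\,dy.$$
The map $F$ is continuous, homogeneous and smooth off $\ell$. For small $\epsilon$ it vanishes only at $0$, and
$$F(u,x)=(u+a'(x),c'(x))\quad\text{for }|x|\le2\kappa u.$$
Here $a'$ is homogeneous and smooth off $0$, and $c'=S_\epsilon c$ is formed with the marginal density of $\varphi$ on $\R^k$. Thus $c'\in H(\R^k)$ represents $\sm[c]$.

The last formula shows that $F$ is a local homeomorphism along $\ell^\circ$ and a local diffeomorphism for $0<|x|<2\kappa u$. The part of the unit sphere where $|x|\ge\kappa u$ is compact, and $b$ is regular on it. As in the proof of Lemma 5, $DF$ is invertible there for small $\epsilon$. Hence $F/|F|$ is a local homeomorphism of $S^k$. It is therefore a homeomorphism, and it is a diffeomorphism off the point $e$ where $\ell$ meets $S^k$.

In the chart about $e$ given by the hyperplane $u=1$, this homeomorphism is $x\mapsto c'(x)/(1+a'(x))$. It carries a small round sphere about $e$ onto a smooth radial graph, and it acts on directions by the diffeomorphism $\theta=c'/|c'|$ of $S^{k-1}$. Compose it with a radial diffeomorphism of $S^k$ which makes that graph round. Restricting to the complementary round disc, we obtain an extension of $\theta$ to a diffeomorphism of $D^k$. By Fact 2.4 (1), $\theta$ is isotopic to the identity.\qed

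\section{Proof of Theorem 4 in the case $m\ge6$}
We first explain how to place the maps of Lemma 9 along a cone. Let $\sigma$, $(u,x)$ and $\rho$ be as in Section 4, and let $\Delta'\subset B_\sigma$ be a $k$-simplex on which $|x|_\infty<\epsilon$. For $g\in L(\Delta')$ set
$$\tilde g(u,x)=\big(u,\ \rho(u)\,g(x/\rho(u))\big)\ \text{ if }\rho(u)>0,\qquad\tilde g(u,x)=(u,x)\ \text{ otherwise}.$$
This is a conical homeomorphism supported in $U_\epsilon\cup\partial\sigma$, and it lies in $C(B)$ if $\epsilon$ is small. The map $g\mapsto\tilde g$ carries linear families to linear families.

If $\rho(u)>0$ and $g$ is regular at $x/\rho(u)$, then $\tilde g$ is regular at $(u,x)$, since its linear parts are block triangular. As in the proof of Lemma 6, $\tilde g$ is uniform along the proper faces of $\sigma$. Its normal map along the facet $u_1=0$, in the coordinates $(u_1,x)$, is $\hat g$. Here and below we agree that the normal map along the cone $\{0\}$ is the map itself, and that $B_{\{0\}}=B$.
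\gap{\it Proof of the surjectivity in Theorem 4 (ii)}. A chain in $\Ch(B)$ is given by distinct cones $\sigma_1,\ldots,\sigma_q\subset B$ of codimension five in one fan, together with its values $\gamma_j\in G$ on the $\sigma_j^\circ$. Applying $(*)$ successively, choose small $\epsilon_j$ so that the sets $U_{\epsilon_j}(\sigma_j)$ are disjoint. Along $\sigma_j$ use the normal coordinates fixed in the definition of $z$.

Take a small 5-simplex $\Delta_j\subset B_{\sigma_j}$ with vertex $0$. By Lemma 9 (2) there is $h_j\in L(\Delta_j)$, regular off $0$, whose tangent map at $0$ represents $\gamma_j$. Set $f=\tilde h_1\circ\cdots\circ\tilde h_q$. Then $f$ is regular outside $\bigcup\sigma_j$, and its normal map at almost every point of $\sigma_j$ is $(dh_j)_0$. Hence $z(f)$ is the given chain.\qed
\gap{\it Proof of the injectivity in Theorem 4 (ii)}. A path from $f\circ g^{-1}$ to the identity gives a path from $f$ to $g$ by composition on the right. By Lemma 7 (2) it therefore suffices to join to the identity each $f\in C(B)$ with $z(f)=0$.

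Choose a fan on which $f$ is linear. Let $E=B$ if $B\ne\R^m$. Otherwise let $E$ be the closure of the complement of one $m$-dimensional cone of the fan. In both cases $f$ is regular outside $E$, and $E$ is the cone over a PL ball. By Fact 2.6, after subdividing we obtain subfans
$$\cS_0\supset\cS_1\supset\cdots\supset\cS_q=\emptyset,\qquad|\cS_0|=E,$$
with the following property. Each $\cS_{j+1}$ is obtained from $\cS_j$ by removing a maximal cone $\tau$ and a facet $\sigma$ of $\tau$ which is a proper face of no other cone of $\cS_j$. In the last removal $\tau$ is a ray and $\sigma=\{0\}$.

The map $f$ is adapted to $\cS_0$, and by Lemma 7 (1) the condition $z(f)=0$ persists along paths. Hence it is enough to prove the following.
\gap{\bf Statement 11}. {\it Let $f\in C(B)$ be adapted to $\cS_j$, with $z(f)=0$. If $j<q-1$, then $f$ is joined in $C(B)$ to a map adapted to $\cS_{j+1}$. If $j=q-1$, then $f$ is joined in $C(B)$ to the identity.}
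\gap
Let $\tau$ and $\sigma$ be the cones to be removed, and let $k$ be the codimension of $\tau$. Use the coordinates $(u,x)$ of $\tau$, numbered so that $\sigma$ is the facet $u_1=0$. We proceed in three steps.
\gap{\it First, $f$ is joined to a map $f'$ which is adapted to $\cS_j-\{\tau\}$ and uniform along $\tau$.}

If $k=0$, then $f$ is linear on $\tau$, and we take $f'=f$. Otherwise, by Lemma 6, it suffices to show that the normal map $c\in\Reg(B_\tau)$ of $f$ along $\tau$ is trivial. This is automatic for $k\le4$, and it follows from $z(f)=0$ for $k=5$.

Let $k\ge6$, and let $b\in C(\R^{k+1})$ be the normal map of $f$ along $\sigma$. Near $\sigma^\circ$ the set $|\cS_j|$ coincides with $\tau$. Hence $b$ is regular outside the ray $\{u_1\ge0,\ x=0\}$. Computing the tangent map of $f$ at a point of $\tau^\circ$ near $\sigma^\circ$ from (2) of Section 4, we see that the normal map of $b$ along this ray is $c$, up to composition on the left with $\GL_k^+$. By Lemma 10, $c$ is trivial.
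\gap{\it Secondly, $f'$ is joined to a map $f''$ which is adapted to $\cS_j-\{\tau\}$ and has trivial normal map along $\sigma$.}

The cone $\sigma$ is maximal in $\cS_j-\{\tau\}$, so the normal map $b'$ of $f'$ along $\sigma$ lies in $\Reg(B_\sigma)$. It is trivial if $k+1\le4$. It is also trivial if $k+1=5$, because $z(f')=0$. In these cases take $f''=f'$.

Let $k\ge5$. Apply (2) of Section 4 to $f'$ and $\tau$. We find a small $\epsilon$ and a $k$-dimensional cone $\xi\subset B_\tau$ such that $f'$ agrees with a single linear map $M$ on the open set
$$O=U_\epsilon(\tau)\cap\{x\in\Int\xi\}.$$
Choose a $k$-simplex $\Delta'\subset\Int\xi$ on which $|x|_\infty<\epsilon$. By Lemma 9 (1) there is a path $g_t$ in $L(\Delta')$ such that $g_0=\id$, $g_1$ is regular everywhere, and $\sm[\hat g_1]=\sm[b']^{-1}$.

Form the maps $\tilde g_t$ along $\tau$. They are supported in $O\cup\partial\tau$, and so
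$$f'\circ\tilde g_t=f'+M(\tilde g_t-\id).$$
This is a linear family, and hence a path in $C(B)$. Let $f''$ be its end point. It equals $M\circ\tilde g_1$ on $O$ and is regular there. Its germ at any point outside $O\cup\partial\tau$ is that of $f'$. Along each proper face of $\tau$ it is a sum of uniform maps. Since $O$ meets no cone of $\cS_j-\{\tau\}$ for small $\epsilon$, the map $f''$ is adapted to $\cS_j-\{\tau\}$.

The normal map of $f''$ along $\sigma$ is $b'\circ\hat g_1$. The map $b'$ is linear on the open set $\{x\in\Int\xi,\ |x|_\infty<\epsilon u_1\}$, which contains all nonzero points of the cone over $\{1\}\times\Delta'$. By Lemma 5 (2), $b'\circ\hat g_1$ is trivial.
\gap{\it Thirdly, we remove $\sigma$.}

If $\sigma\ne\{0\}$, then Lemma 6 joins $f''$ to a map adapted to $\cS_{j+1}$. If $\sigma=\{0\}$, then $f''$ is its own normal map. Being trivial, it is joined to the identity in $\Reg(B)$. This proves Statement 11 and completes the proof of Theorem 4.\qed

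\section{Proofs of Theorem 3 and the corollary}
{\it Proof of Theorem 3}. The case $n=4$ is contained in Theorem 2 (i). Let $n\ge5$, and replace $L_n$ by $C(B)$ as in Section 3. Choose a simplicial cone $\tau\subset B$ of codimension four, its facet $\sigma=\{u_1=0\}$, and a small 4-simplex $\Delta'\subset B_\tau$. We show that the map $L(\Delta')\to C(B)$, $g\mapsto\tilde g$, formed along $\tau$, is injective on $\pi_i$.

Let $g_p$, $p\in S^i$, be a family in $L(\Delta')$ with $g_{p_0}=\id$. Assume that $\tilde g_p$ extends to a linear family $f_p$ in $C(B)$, $p\in D^{i+1}$. All the $f_p$ are uniform along some simplicial cone $\sigma'\subset\sigma$ of codimension five. Let $c_p\in C(\R^5)$ be their normal maps along $\sigma'$. For $p\in S^i$ we have $\hat g_p=\bar A_p\circ c_p$, where $\bar A_p\in\GL_5^+$ is the map induced by $A_p$ on the normal space. Hence
$$\bar A_p\circ c_{(1-t)p+tp_0},\qquad0\le t\le1,$$
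is a based homotopy in $C(\R^5)$ from $\hat g_p$ to a family of linear maps.

By Theorem 4 (i) and Fact 2.3,
$$\pi_iC(\R^5)=\pi_i\SO(5)\times\pi_i\Diff(D^4,\partial),$$
and $g\mapsto\hat g$ maps $\pi_iL(\Delta')$ isomorphically onto the second factor. We have shown that $[\hat g]$ also lies in the first factor. Therefore $[g]=0$.\qed
\gap{\it Proof of the corollary}. Let $n\le4$. By Fact 2.6 we can assume that $h\in L(\Delta)$ for a simplex $\Delta$ containing $X$. If $n\le3$, the statement follows from Theorem 1.

Let $n=4$. Choose a 4-simplex $\Delta'$ disjoint from $\Delta$, and a 4-simplex $\Delta''$ containing both. Let $B$ be the cone over $\{1\}\times\Delta$. By Theorem 4 (i), $\hat h$ is joined in $C(B)$ to some $f\in\Reg(B)$. By Fact 2.2 and Lemma 5 (1) there is $g\in L(\Delta')$, regular everywhere, with $\sm[\hat g]=\sm[f]^{-1}$ in $G$. Then $\hat h\circ\hat g$ is joined to $f\circ\hat g$, which is trivial by Lemma 5 (2). Hence $h\circ g$ is linearly isotopic to the identity in $L(\Delta'')$. Since $h\circ g=h$ on $X$, the restriction of this isotopy to $X$ is the required path.

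Let $n\ge5$ and $X=\Delta$. By Theorem 2 (ii) and Fact 2.7, there are $h\in L(\Delta)$ and an $(n-5)$-plane $V$ such that $z_V(h)$ is nonzero on an open $(n-5)$-simplex in $V\cap\Int\Delta$. Assume that a path of embeddings as in the statement exists. At almost every point of that simplex, the tangent maps of the embeddings induce a path in $C(\R^5)$ from the identity to the normal map of $h$. This contradicts the choice of $h$.\qed

\end{document}
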